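\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbK}{\mathbb K}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\W}{\mathcal W}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\page}{\mathsf P}

\title[Hochschild cohomology of partially wrapped Fukaya categories]{Hochschild cohomology of partially wrapped Fukaya categories: symplectic cohomology and closed Reeb orbits}
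\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hochschild cohomology of the partially wrapped Fukaya category of a Weinstein pair, of any dimension, is isomorphic as a graded algebra to a symplectic cohomology of the pair. We then show that it is computed by the cohomology of the manifold together with the closed Reeb orbits that cross the stop at most once. An orbit missing the stop contributes two generators, and an orbit crossing it once contributes one. For surfaces, this explains the description of the Hochschild cohomology of graded gentle algebras by boundary components and winding numbers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Hochschild cohomology of a Fukaya category controls its deformations, and one would like to compute it from the underlying symplectic manifold. For the wrapped Fukaya category of a Weinstein manifold this can be done. By Ganatra's theorem \cite{Gan} and the generation results of \cite{CDGG,GPS2}, Hochschild cohomology is isomorphic to symplectic cohomology, which is built from the cohomology of the manifold and the closed Reeb orbits at infinity.

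Much less is known when there are stops. The best understood case is that of surfaces, whose partially wrapped Fukaya categories are perfect derived categories of graded gentle algebras \cite{HKK,LP}. Here one can work with a bimodule resolution. This was done in \cite{CSSS} for ungraded algebras, in \cite{BSW} in degree two, and in \cite{BSSWW,Opp} in general; see also \cite{LW} for the symmetric square of an annulus. The answer depends on the stops in a curious way. A boundary component without stops contributes infinitely many classes, a component with exactly one stop contributes a single class, and a component with two or more stops contributes nothing. In the introduction of \cite{BSSWW}, Bian, Schroll, Solotar, Wang and Wen state the expectation that the isomorphism with symplectic cohomology has a counterpart in the presence of stops. In this paper we prove such an isomorphism for Weinstein pairs of every dimension.

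The first problem is to find the right symplectic cohomology. The versions in \cite{Syl,GPS1} use only orbits which avoid the stop, and this is not enough. For a disc with one stop there is no such orbit and the cohomology of the disc is non zero, but the Fukaya category vanishes. Instead, we allow every positive contact isotopy $\psi_t$ of the boundary which never brings the stop $\ff$ back to itself, that is, such that $\psi_t(\ff)\cap\ff=\emptyset$ for $t>0$. We define $\SH^*(X,\ff)$ as the direct limit of the fixed point Floer cohomology groups of $\psi_t$, for an isotopy which goes as far as possible under this constraint (Definition~\ref{def:SH}). For $\ff=\emptyset$ this is the usual symplectic cohomology.

\begin{Thm}[Theorem~\ref{thm:SH}]\label{intro:SH}
For every Weinstein pair $(X,\ff)$ there is an isomorphism of graded algebras
\[
\HH^*(\W(X,\ff))\cong \SH^*(X,\ff).
\]
\end{Thm}

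We then determine the generators of this group. We thicken the stop to a compact hypersurface $\page$, the \emph{page}, and consider contact forms which are \emph{adapted} to it (Definition~\ref{def:adapted}). These have a standard form near $\page$, with Reeb flow transverse to the interior of $\page$, and are arbitrary elsewhere.

\begin{Thm}[Theorem~\ref{thm:orbits}]\label{intro:orbits}
Let $(X,\ff)$ be a Weinstein pair of dimension $2n$, equipped with a generic adapted contact form. Then $\HH^*(\W(X,\ff))$ is the cohomology of a complex with a basis consisting of
\begin{enumerate}
\item[$(1)$] a basis of $\rmH^*(X;\bbK)$,
\item[$(2)$] two elements, of degrees $n-\CZ(\gamma)-1$ and $n-\CZ(\gamma)$, for each closed Reeb orbit $\gamma$ which is disjoint from the page,
\item[$(3)$] one element, of degree $n-\CZ(\gamma)$, for each closed Reeb orbit $\gamma$ which meets the page exactly once.
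\end{enumerate}
In particular, orbits meeting the page more than once do not contribute.
\end{Thm}

On a surface the closed Reeb orbits are the multiples of the boundary components, and we obtain the three cases described above, see Table~\ref{table:surfaces}. In any dimension, Theorem~\ref{intro:orbits} bounds the space of first order deformations of $\W(X,\ff)$ by a count of orbits. Conversely, it produces closed orbits from Hochschild classes.

Let us indicate what we take from earlier work. The idea of computing Hochschild cohomology as the Floer cohomology of the diagonal in $X^-\times X$ comes from \cite{Gan}. We use it in the form proved for stopped manifolds by Ganatra, Pardon and Shende \cite{GPS2}; see also \cite{BC}, and \cite{KSZ} for a related result on Tamarkin categories. Floer cohomology of arbitrary contact isotopies is studied in \cite{MU,Ulj}, and our adapted forms are a variant of the sutured contact forms of \cite{CGHH}. For Lefschetz fibrations, Seidel conjectured an exact sequence relating Hochschild cohomology, $\rmH^*(X)$ and the Floer cohomology of the monodromy \cite{Sei01}, see also \cite{Sei17}. Work in this direction has been announced by Perutz, by Abouzaid and Ganatra, and by Bai and Seidel \cite{Bai}. That conjecture is the model for item (3) of Theorem~\ref{intro:orbits}. The new points here are that, for an arbitrary Weinstein pair, the diagonal can be wrapped cofinally through graphs, and that these graphs can be chosen so that all their fixed points at infinity are known.

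We do not compare Gerstenhaber brackets, and we do not identify our isomorphism with a closed--open map defined by punctured discs. The orbifold points and fully stopped boundary components which are also allowed in \cite{BSSWW} lie outside our setting.

The paper is organised as follows. Section~\ref{sec:prelim} collects the results on Fukaya categories that we use and describes how Floer cohomology changes when a fixed point appears at infinity. In Section~\ref{sec:SH} we define $\SH^*(X,\ff)$ and prove Theorem~\ref{intro:SH}. Section~\ref{sec:geometric} contains the proof of Theorem~\ref{intro:orbits}, and Section~\ref{sec:applications} gives applications.

\medskip

\textbf{Conventions:} $\bbK$ is a field. We fix grading and orientation data on $X$ as in \cite{GPS2}, so that all groups are $\mathbb Z$-graded. Hamiltonian vector fields are defined by $\omega(-,X_H)=dH$, and $H^t$ denotes the time $t$ flow of $H$. The Conley--Zehnder index $\CZ$ is taken with respect to the grading of $X$, and is normalised so that the shortest orbit on a generic ellipsoid in $\bbC^n$ has index $n+1$. Multiple covers of an orbit count as distinct closed orbits.

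\section{Preliminaries}\label{sec:prelim}

In this section we fix notation and state the results on which our proofs rest.

\subsection{Weinstein pairs}

Let $(X,\lambda)$ be a connected Weinstein manifold of finite type and dimension $2n$, with Liouville vector field $Z$, core $\fc_X$ and boundary at infinity $Y=\partial_\infty X$. The complement $SY=X\setminus\fc_X$ is the symplectization of $Y$. We identify a subset of $Y$ with the cone over it in $SY$.

A function $H$ on $SY$ is \emph{homogeneous} if $ZH=H$; in that case $\lambda(X_H)=H$. Contact forms $\alpha$ on $Y$ correspond to positive homogeneous functions $A=\lambda/\alpha$, and the Reeb flow of $\alpha$ is the flow of $A$ on $\{A=1\}$.

A \emph{Weinstein pair} $(X,\ff)$ consists of $X$ and the core $\ff$ of a \emph{Weinstein hypersurface} $F_0\subset Y$. This is a compact hypersurface with boundary, possibly disconnected or empty, on which some contact form restricts to a Weinstein structure. We denote by $F$ the completion of $F_0$. As in \cite[\S1]{GPS2}, we make the generic assumption that the critical cocores of $X$ and of $F$ are properly embedded, and that those of $X$ avoid $\ff$ at infinity.

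\subsection{Partially wrapped Fukaya categories}

Let $(M,\lambda_M)$ be a Liouville manifold and $\fg\subset\partial_\infty M$ a closed subset. Lagrangians are exact, cylindrical at infinity and equipped with brane data. An isotopy $L_t$ is \emph{positive} if $\lambda_M(\partial_tL_t)>0$ at infinity. We write $\HW^*_{\fg}(L,K)$ for the cohomology of the morphism complexes of the partially wrapped Fukaya category $\W(M,\fg)$. We use the following facts.

\begin{enumerate}[label=(W\arabic*),leftmargin=3em]
\item\label{W1} (\cite[\S3.3]{GPS1}.) If $L$ and $K$ are disjoint at infinity, the Floer cohomology $\HF^*(L,K)$ is defined. A positive isotopy from $L$ to $L^w$ induces continuation maps $\HF^*(L,K)\to\HF^*(L^w,K)$ and $\HF^*(K,L^w)\to\HF^*(K,L)$. They are compatible with concatenation, with products and with homotopies of positive isotopies. They are isomorphisms if the isotopy stays disjoint from $K$ at infinity. For a short isotopy, $\HF^*(L^w,L)\cong\rmH^*(L;\bbK)$.

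\item\label{W2} (\cite[\S3.4, Lemma 3.29]{GPS1}, \cite[\S2]{GPS2}.) Positive isotopies avoiding $\fg$ induce isomorphisms in $\W(M,\fg)$. Such an isotopy $(L_t)_{t\ge0}$ is \emph{cofinal} if there is a contact form $\beta$ on $\partial_\infty M\setminus\fg$ with
\[
\int_0^\infty\min_{\partial_\infty L_t}\beta(\partial_tL_t)\,dt=\infty .
\]
This holds in particular if $\partial_\infty L_t$ leaves every compact subset of $\partial_\infty M\setminus\fg$. For a cofinal isotopy, $\HW^*_\fg(L_0,K)=\varinjlim_t\HF^*(L_t,K)$. One may equally use a cofinal negative isotopy of $K$. If $M^-$ denotes $M$ with the form $-\lambda_M$, then $\W(M^-,\fg)=\W(M,\fg)^{\mathrm{op}}$.

\item\label{W3} (\cite[Theorem 1.10, Proposition 1.11]{GPS2}.) Suppose that $\fg$ is a Legendrian submanifold and that $L^w$ is obtained from $L$ by a positive isotopy which passes through $\fg$ once, transversally. Then there is an exact triangle $L^w\to L\to D\to$ in $\W(M,\fg)$ whose first map is the continuation map. Here $D$ is the linking disc, a Lagrangian disc near infinity which meets the cylinder over $\fg$ transversally in one point. The Lagrangian $L^w$ is isotopic to a boundary connected sum of $L$ and $D$.
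\end{enumerate}

From now on $M=X^-\times X$, and $\Delta\subset M$ is the diagonal. Put $\fc=\fc_X\cup\ff\subset X$. The \emph{product stop} $\ff^\times\subset\partial_\infty M$ is the boundary at infinity of $\fc\times\fc$. A \emph{positive} (resp.\ \emph{negative}) \emph{pushoff} $\Delta^+$ (resp.\ $\Delta^-$) of $\Delta$ is the result of a positive (resp.\ negative) isotopy starting at $\Delta$ which is disjoint from $\ff^\times$ at all non zero times.

\begin{Thm}[{\cite[Theorem 1.5, Proposition 1.6, Corollary 1.18]{GPS2}}]\label{thm:GPS}
Let $(X,\ff)$ be a Weinstein pair. For a suitable choice of Floer data there is a fully faithful functor
\[
\W(X,\ff)^{\mathrm{op}}\otimes\W(X,\ff)\longrightarrow\W(M,\ff^\times)
\]
whose image generates the target, and under which the Yoneda module $\mathrm{Hom}(\Delta^-,-)$ of a negative pushoff pulls back to the diagonal bimodule.
\end{Thm}

\begin{Cor}\label{cor:diagonal}
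For any positive pushoff $\Delta^+$ there is an isomorphism of graded algebras $\HH^*(\W(X,\ff))\cong\HW^*_{\ff^\times}(\Delta^+,\Delta^+)$.
\end{Cor}

\begin{proof}
The functor in Theorem~\ref{thm:GPS} is a Morita equivalence, so pulling back modules along it is fully faithful. Hochschild cohomology is the endomorphism algebra of the diagonal bimodule. By the Yoneda lemma it is therefore isomorphic to $\HW^*_{\ff^\times}(\Delta^-,\Delta^-)^{\mathrm{op}}$. Exchanging the two factors of $M$ is an isomorphism $M^-\to M$ which preserves $\ff^\times$ and takes $\Delta^+$ to a negative pushoff. The result now follows from $\W(M^-,\ff^\times)=\W(M,\ff^\times)^{\mathrm{op}}$.
\end{proof}

\subsection{Floer cohomology of a contact isotopy}

A \emph{contact isotopy} is a piecewise smooth path $\psi_t$ of symplectomorphisms of $SY$, with $\psi_0=\mathrm{id}$, generated by homogeneous Hamiltonians $H_t$. It is \emph{positive} if $H_t>0$. Cutting off $H_t$ near the core gives a Hamiltonian isotopy of $X$, and we denote the graph of its time $t$ map by $\Gamma_t\subset M$. This is a cylindrical Lagrangian, which inherits brane data from $\Delta$. Up to compactly supported Hamiltonian isotopy it does not depend on the cut-off. At a point $(z,\psi_tz)$ near infinity we have
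\begin{equation}\label{eq:speed}
\lambda_M(\partial_t\Gamma_t)=H_t(\psi_tz).
\end{equation}
Thus the graphs of a positive contact isotopy form a positive isotopy of Lagrangians. The graph $\Gamma_t$ avoids $\ff^\times$ if and only if $\psi_t(\ff)\cap\ff=\emptyset$.

The fixed points of $\psi_t$ in $SY$ come in rays, which are the points of $\partial_\infty\Gamma_t\cap\partial_\infty\Delta$. If there are none, we set
\[
\HF^*(\psi_t):=\HF^*(\Gamma_t,\Delta).
\]
This is the fixed point Floer cohomology of the extension of $\psi_t$ to $X$. It is a direct sum over the free homotopy classes of loops in $X$, and continuation maps respect this decomposition. By Sard's theorem, a positive isotopy meets a given Legendrian only for a closed set of times of measure zero. We tacitly avoid these times when taking direct limits.

A \emph{crossing} of a positive contact isotopy is a pair consisting of a time $T>0$ and a ray of fixed points $z$ of $\psi_T$. It is \emph{transverse} if $\ker(d_z\psi_T-1)=\bbR Z$. This says exactly that $\partial_\infty\Gamma_t$ passes transversally through $\partial_\infty\Delta$. The \emph{class} of the crossing is the free homotopy class of the loop $(\psi_tz)_{0\le t\le T}$.

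\begin{Lem}\label{lem:wall}
Suppose that a positive contact isotopy has exactly one crossing in $[a,b]$, which is transverse and occurs in $(a,b)$. Then, for some integer $d$, the map $\HF^*(\psi_a)\to\HF^*(\psi_b)$ is either injective with cokernel $\bbK$ in degree $d$, or surjective with kernel $\bbK$ in degree $d+1$. This kernel or cokernel belongs to the class of the crossing.
\end{Lem}

\begin{proof}
We use $\Lambda=\partial_\infty\Delta$ as a stop in $M$. Let $\Delta_\epsilon$ be the graph of a Reeb flow for a small time $\epsilon>0$. As $\epsilon$ decreases to $0$, these graphs form a negative isotopy which falls into $\Lambda$, and which is therefore cofinal. By \ref{W1} and \ref{W2},
\[
\HW^*_\Lambda(L,\Delta_\epsilon)\cong\HF^*(L,\Delta)
\]
for every $L$ disjoint from $\Lambda$ at infinity, compatibly with continuation maps in $L$. Applying this functor to the triangle $\Gamma_b\to\Gamma_a\to D\to$ of \ref{W3} gives a long exact sequence
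\[
\cdots\to\HF^*(D,\Delta)\to\HF^*(\psi_a)\to\HF^*(\psi_b)\to\HF^{*+1}(D,\Delta)\to\cdots .
\]
Since $D$ meets $\Delta$ transversally in one point, $\HF^*(D,\Delta)$ is one-dimensional. This proves the first statement.

The Euler characteristic of the summand of $\HF^*(\psi_t)$ in a given class is the signed count of fixed points in that class. It can change only if a fixed point in that class escapes to infinity. This proves the second statement.
\end{proof}

We call $d$ the \emph{degree} of the crossing. By the last part of \ref{W3}, it is the degree of the one new intersection point of $\Gamma_b$ with $\Delta$. Hence it is a Maslov index. It depends only on the linearisation of the isotopy along the loop through $z$, and it is constant in families of transverse crossings.

A closed Reeb orbit gives a whole circle of fixed rays. The usual perturbation \cite{CFHW,BO} takes the following form in our setting.

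\begin{Lem}\label{lem:circle}
Let $\gamma$ be a nondegenerate closed orbit of $A$ of period $T$. Let $\chi$ be a homogeneous function such that $\chi/A$ is a Morse function on the circle underlying $\gamma$. For small $\eta>0$, the crossings of $A^t\chi^\eta$ near $\gamma$ and near time $T$ are transverse. They correspond to the critical points of $\chi/A$ on this circle and occur at the times $T-\eta\chi/A+O(\eta^2)$. A local minimum of the crossing time has degree $n-\CZ(\gamma)$, and a local maximum has degree $n-\CZ(\gamma)-1$.
\end{Lem}

\begin{proof}
Consider the equation $A^t\chi^\eta(z)=z$ with $A(z)=1$. Since $\gamma$ is nondegenerate, the implicit function theorem solves all its components but one, for $t$ and for the coordinates of $z$ normal to $\gamma$. The solutions are functions of $\eta$ and of the position along $\gamma$, and $t=T-\eta\chi(z)+O(\eta^2)$. The remaining equation is $A(\chi^\eta z)=A(z)$. After division by $\eta$, it converges smoothly to $X_A\chi=0$ as $\eta\to0$, and the latter equation has only simple zeros on $\gamma$. This gives the crossings and their transversality.

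The new intersection points are those obtained by perturbing the circle of orbits of a Hamiltonian whose slope increases through $T$. Their degrees are computed in \cite{CFHW,BO}: they are the generators of the Morse cochain complex of the action on the circle, placed in degrees $n-\CZ(\gamma)-1$ and $n-\CZ(\gamma)$. The action is minus the crossing time.
\end{proof}

The proof is local on the circle and uses only the first order term of the perturbation. It therefore applies near a nondegenerate critical point of $\chi/A$ to any perturbation with first order term $\chi$.

\section{Symplectic cohomology of a Weinstein pair}\label{sec:SH}

In this section we fix a Weinstein pair $(X,\ff)$, define its symplectic cohomology and compare it with Hochschild cohomology.

\subsection{Complete wrappings}

\begin{Def}\label{def:SH}
A \emph{wrapping} of $(X,\ff)$ is a positive contact isotopy $(\psi_t)_{t\ge0}$ such that $\psi_t(\ff)\cap\ff=\emptyset$ for all $t>0$. It is \emph{complete} if there are a continuous homogeneous function $e\colon SY\to[0,\infty)$, vanishing exactly on $\ff$, and a constant $C$ such that
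\begin{equation}\label{eq:complete}
e(z)+e(\psi_tz)\le C\,H_t(\psi_tz)
\end{equation}
for all $z\in SY$ and all sufficiently large $t$. The \emph{symplectic cohomology} of the pair is
\[
\SH^*(X,\ff):=\varinjlim_{t\to\infty}\HF^*(\psi_t),
\]
where $\psi_t$ is a complete wrapping.
\end{Def}

Independence of the wrapping will follow from Theorem~\ref{thm:SH}. If $\ff=\emptyset$, any Reeb flow is a complete wrapping, and we recover the usual definition of $\SH^*(X)$. In general, we first push the stop off itself and then flow, on both sides, by a Hamiltonian which fixes the stop.

\begin{Lem}\label{lem:wrapping}
Let $A>0$ and $h\ge0$ be smooth homogeneous functions, and let $N$ be the zero set of $h$. Let $s>0$ and $\rho=A^s$. Suppose that
\begin{enumerate}
\item[$(1)$] $\ff\subset N$, $\rho(N)\cap N=\emptyset$ and $A^t(\ff)\cap\ff=\emptyset$ for $0<t\le s$,
\item[$(2)$] there are a continuous homogeneous function $e\ge0$, vanishing exactly on $\ff$, and a constant $C_0$ with $e(h^tz)\le C_0A(z)$ for all $z\in SY$ and $t\in\bbR$.
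\end{enumerate}
Then the following is a complete wrapping:
\begin{equation}\label{eq:psi}
\psi_t=\begin{cases}A^t&\text{if }0\le t\le s,\\ h^{(t-s)/2}\,\rho\,h^{(t-s)/2}&\text{if }t\ge s.\end{cases}
\end{equation}
In particular, every Weinstein pair has a complete wrapping.
\end{Lem}

\begin{proof}
Since $h\ge0$, its differential vanishes on $N$, so its flow fixes $N$ pointwise. Hence $\psi_t(\ff)\cap\ff=\emptyset$ for all $t>0$. Let $t\ge s$, and put $\tau=(t-s)/2$ and $z'=h^\tau z$. Then
\[
H_t(\psi_tz)=\tfrac12\big(h(z')+h(\rho z')\big)\ge c_0A(z')
\]
for some constant $c_0>0$, because $\rho(N)\cap N=\emptyset$ and $Y$ is compact. So the isotopy is positive. Moreover,
\[
e(z)+e(\psi_tz)=e(h^{-\tau}z')+e(h^\tau\rho z')\le 2C_0A(z'),
\]
which gives \eqref{eq:complete}.

For the last statement, let $A$ correspond to a contact form for which $F_0$ is a Weinstein hypersurface. Its Reeb flow is transverse to $F_0$, so (1) holds for small $s$ if $h$ vanishes exactly on $\ff$. Condition (2) then holds with $e=h$.
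\end{proof}

\subsection{Comparison with Hochschild cohomology}

The wrapping which defines morphisms in $\W(M,\ff^\times)$ takes place in the boundary of the product, and in general it destroys the property of being a graph. The next lemma shows that graphs nevertheless suffice.

\begin{Lem}\label{lem:cofinal}
The graphs $(\Gamma_t)_{t\ge1}$ of a complete wrapping form a cofinal isotopy in $(M,\ff^\times)$.
\end{Lem}

\begin{proof}
Extend $e$ by zero on $\fc_X$. The function $e(z_1)+e(z_2)$ on $M$ is continuous and homogeneous, and its zero set is $\fc\times\fc$. The complement of this zero set is the symplectization of $\partial_\infty M\setminus\ff^\times$. By a partition of unity, there is a smooth homogeneous function $K$ on this complement with $0<K\le e(z_1)+e(z_2)$. Then $\beta=\lambda_M/K$ is a contact form on $\partial_\infty M\setminus\ff^\times$. By \eqref{eq:speed} and \eqref{eq:complete}, for large $t$ we have
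\[
\beta(\partial_t\Gamma_t)=\frac{H_t(\psi_tz)}{K(z,\psi_tz)}\ge\frac1C
\]
at every point of $\partial_\infty\Gamma_t$. The criterion in \ref{W2} applies.
\end{proof}

\begin{Prop}\label{prop:limit}
For every complete wrapping and every $\epsilon>0$ there is a canonical isomorphism
\[
\varinjlim_t\HF^*(\Gamma_t,\Delta)\cong\HW^*_{\ff^\times}(\Gamma_\epsilon,\Gamma_\epsilon).
\]
\end{Prop}

\begin{proof}
Choose generic sequences $t_i\nearrow\infty$ and $\epsilon_j\searrow0$. Then each $\Gamma_{t_i}$ is disjoint at infinity from $\Delta$ and from all $\Gamma_{\epsilon_j}$. The groups $V_{ij}=\HF^*(\Gamma_{t_i},\Gamma_{\epsilon_j})$ form a direct system in both indices.

Fix $i$. For large $j$, the isotopy from $\Delta$ to $\Gamma_{\epsilon_j}$ avoids $\Gamma_{t_i}$ at infinity. Therefore $\varinjlim_jV_{ij}\cong\HF^*(\Gamma_{t_i},\Delta)$ by \ref{W1}.

Now fix $j$. By Lemma~\ref{lem:cofinal}, $\varinjlim_iV_{ij}=\HW^*_{\ff^\times}(\Gamma_1,\Gamma_{\epsilon_j})$. The continuation maps between the objects $\Gamma_t$, $t>0$, are isomorphisms in $\W(M,\ff^\times)$. So these limits, and also their limit over $j$, are all identified with $\HW^*_{\ff^\times}(\Gamma_\epsilon,\Gamma_\epsilon)$. The result follows by exchanging the two limits.
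\end{proof}

The proof also describes the product on $\SH^*(X,\ff)$. Represent one class in $\HF^*(\Gamma_t,\Delta)$. Since $\varinjlim_{t'}\HF^*(\Gamma_{t'},\Gamma_t)$ is again $\SH^*(X,\ff)$, a second class can be represented in $\HF^*(\Gamma_{t'},\Gamma_t)$ for large $t'$. Their product is the triangle product, an element of $\HF^*(\Gamma_{t'},\Delta)$. With this product, the isomorphism of Proposition~\ref{prop:limit} is an isomorphism of algebras.

\begin{Thm}\label{thm:SH}
For every Weinstein pair $(X,\ff)$ and every complete wrapping, there is an isomorphism of graded algebras $\HH^*(\W(X,\ff))\cong\SH^*(X,\ff)$.
\end{Thm}

\begin{proof}
For $\epsilon>0$, the graph $\Gamma_\epsilon$ is a positive pushoff of the diagonal. Combine Corollary~\ref{cor:diagonal} with Proposition~\ref{prop:limit}.
\end{proof}

\section{Geometric interpretation}\label{sec:geometric}

We now construct a complete wrapping whose crossings can be listed. Away from the boundary of the page the idea is simple. We slow the Reeb flow down so that it never reaches the page, and let $\rho$ jump over the slow region. The time needed to go once around an orbit then depends on the starting point and has a single minimum, which gives a single crossing. Most of the work consists in showing that the boundary of the page creates no further crossings.

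\subsection{Adapted contact forms}

Let $r\colon F\to[0,\infty)$ be a homogeneous function which is zero on the core and is smooth and positive elsewhere. Its flow is the Reeb flow of the contact manifold $B=\{r=1\}$. If $n=1$, then $F$ is finite, $r=0$ and $B$ is empty. We give $\bbC$ the Liouville form $\zeta\,d\theta$, where $w=x+iy=\sqrt{2\zeta}\,e^{i\theta}$. On $F\times\bbC$, with coordinates $(p,w)$, the flow of a function $H(r,w)$ is
\begin{equation}\label{eq:flow}
\dot r=0,\qquad\dot x=-\partial_yH,\qquad\dot y=\partial_xH,\qquad\dot p=\partial_rH\cdot X_r.
\end{equation}
Along a trajectory, $p$ therefore follows the Reeb flow of $B$ for the time $\int\partial_rH\,dt$. We call this number the \emph{twist} of the trajectory.

We fix once and for all two smooth functions:
\begin{itemize}
\item $m\colon[0,\infty)\to(0,\infty)$, with $0<m'\le1$, $m(v)>v$ for $v<\frac12$, and $m(v)=v$ for $v\ge\frac12$,
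\item $g\colon[-1,1]\to[0,1]$, with $g=1$ on $[-1,-\frac14]$, $-4<g'<0$ on $(-\frac14,1)$, and $g(c)=\frac12(1-c)^2$ on $[0,1]$.
\end{itemize}
On the complement of the core of $F\times\bbC$, define
\[
u=\sqrt{r\,m(|w|^2/r)},\qquad c=x/u.
\]
Where $r\le2|w|^2$ we have $u=|w|$ and $c=\cos\theta$, and this also defines $u$ for $r=0$. Where $r>2|w|^2$ we have $u>|w|$ and $\partial_ru>0$. The function $u$ is smooth, $u^2$ is homogeneous, and $\partial_xu=c\,m'$. Consider the cones
\[
U=\{r>|w|^2\}\cup\{c>-\tfrac12\},\qquad E=\{c>-\tfrac14\},\qquad\page=\{w\in\bbR_{\ge0}\},
\]
so that $\page\subset E\subset U$.

The set $\overline U$ embeds in $SY$, preserving Liouville forms, in such a way that $\ff=\{r=0,\ w\in\bbR_{>0}\}$. Indeed, the two sets to be identified are cores of the same Weinstein hypersurface, so they have contactomorphic neighbourhoods. It remains to compress $\overline U$ into such a neighbourhood, and the flow of $-yu$ does this. It preserves $\{r=0,\ w>0\}$, keeps $r$ and $yu$ constant, and satisfies $\dot x\ge u$. Hence it moves every closed cone disjoint from $\{r=0,\ w<0\}$ towards $\{r=0,\ w>0\}$.

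We fix such an embedding and call $\page$ the \emph{page}. It defines a compact hypersurface in $Y$ containing $\ff$, whose boundary is the \emph{binding} $\{w=0\}\cong B$.

\begin{Def}\label{def:adapted}
A contact form $\alpha=\lambda/A$ on $Y$ is \emph{adapted} if the following hold.
\begin{enumerate}
\item[(A1)] On $\overline U$ we have $A=\frac12u^2+\sigma$, where $\sigma$ is a homogeneous function of $(r,w)$ which is supported in $\{c\le-\frac14,\ r\ge\frac12|w|^2\}$ and is $C^1$-small on $\{u=1\}$.
\item[(A2)] On $\overline U$ we have $\partial_rA\ge0$, with strict inequality for $w\in\bbR_{<0}$.
\item[(A3)] $B$ has no closed Reeb orbit of period at most $T_0$, where $T_0\ge1$ is the constant of Lemma~\ref{lem:twist} below.
\end{enumerate}
It is \emph{nondegenerate} if all its closed orbits which meet $\page$ at most once are nondegenerate.
\end{Def}

The smallness required in (A1) and the constant $T_0$ depend only on $m$ and $g$. Conditions (A2) and (A3) say that, near the boundary of the page, the return map is a small positive rotation along the Reeb flow of $B$. This is the usual convention in fixed point Floer theory.

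Adapted forms exist. Condition (A3) is achieved by dividing $r$ by a large constant before choosing the embedding. For (A1) and (A2), take
\[
\sigma=\epsilon\,r\,\kappa_1(r/|w|^2)\,\kappa_2(c)
\]
with $\epsilon>0$ small. Here $\kappa_1$ is nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$, and $\kappa_2\ge0$ is supported in $[-1,-\frac14]$ with $\kappa_2(-1)>0$. Outside $\overline U$ the function $A$ is arbitrary.

In $E$, the flow of $A$ rotates $w$ with angular speed $m'\le1$. We record three consequences.
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item\label{R1} Trajectories leave $E$ only at points with $y\ge0$, and enter it only at points with $y\le0$.
\item\label{R2} A passage through $E$, from entry to exit, takes time at least $\pi$ and meets $\page$ exactly once.
\item\label{R3} A closed orbit is disjoint from $\page$ if and only if it is disjoint from $\overline E$.
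\end{enumerate}

\subsection{Slowing down the Reeb flow}

Fix an adapted form and a number $s\in[\frac1{20},\frac1{10}]$ which is not the period of a closed orbit. Put $\rho=A^s$ and
\[
h=\begin{cases}g(c)\,A&\text{on }E,\\ A&\text{outside }E.\end{cases}
\]
This is a smooth homogeneous function with $0\le h\le A$. Its zero set is
\[
N=\{c=1\}=\{w\in\bbR_{>0},\ r\le2|w|^2\}\subset\page.
\]
The flows of $h$ and $A$ agree on $\partial E$, so \ref{R1} also holds for $h$.

\begin{Lem}\label{lem:monotone}
On $\overline U\setminus N$ we have $\partial_xh<0$ and $\partial_rh\ge0$, and $\partial_rh>0$ whenever $y=0$. In particular, $y$ is strictly decreasing along the non constant trajectories of $h$ in $\overline U$. A trajectory of $h$ which enters $E$ never leaves it again.
\end{Lem}

\begin{proof}
Outside $E$ we have $\partial_xh=m'x+\partial_x\sigma<0$, since $x\le-u/4$ and $\sigma$ is small. The statements on $\partial_rh$ are then given by (A2).

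For $x\ge0$ we have $h=\frac14(u-x)^2$, so $\partial_xh=\frac12(u-x)(c\,m'-1)$. This is negative for $c<1$. For $-\frac14<c<0$,
\[
\partial_xh=m'x\,g(c)+\tfrac12u\,(1-c^2m')\,g'(c)<0 .
\]
On all of $E$,
\[
\partial_rh=u\,\partial_ru\,\big(g(c)-\tfrac12c\,g'(c)\big),
\]
and the last factor is positive for $c<1$ by the choice of $g$. At a point of $E\setminus N$ with $y=0$ we have $|c|<1$. Hence $u>|w|$, and so $\partial_ru>0$.

The monotonicity of $y$ follows from \eqref{eq:flow}. After entering $E$, a trajectory has $y<0$ for as long as it stays in $E$. By \ref{R1} it cannot leave.
\end{proof}

\begin{Lem}\label{lem:twist}
There is a constant $T_0\ge1$, depending only on $m$ and $g$, such that each of the following paths, if it is contained in $\overline U$, has $r>0$ and total twist in $(0,T_0)$:
\begin{enumerate}
\item[$(a)$] a trajectory of $A$ along which $w$ goes exactly once around the origin,
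\item[$(b)$] a trajectory of $A$ of duration $s$ whose midpoint lies in the interior of $\page$, followed by a trajectory of $h$ which brings $w$ back to its initial value.
\end{enumerate}
Consequently, for an adapted form none of these paths is closed.
\end{Lem}

\begin{proof}
In case (a) the path crosses the negative real axis. In case (b) the trajectory of $h$ crosses the real axis outside $N$. In both cases $r\ge|w|^2$ at this point, so $r>0$. By (A2) and Lemma~\ref{lem:monotone}, the integrand defining the twist is non negative along the whole path and positive at this point. So the twist is positive.

For the upper bound we rescale so that $r=1$. The point just found then has $|w|\le1$. In case (a), the value of $A$ is therefore bounded, and the angular speed is bounded below. This bounds the duration and the twist.

In case (b), the value of $h$ on the trajectory is bounded above for the same reason. At the two ends of this trajectory we have $c\le\cos(\frac1{40}\min m')<1$, so $h/A$ is bounded below there. Since $A\ge m(0)/2$ at these ends, $h$ is bounded below, while $A$ and $|y|$ are bounded above at the ends. As $y$ is monotone, the trajectory lies in a set of the form
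\[
\{h_0\le h\le h_1,\ |y|\le y_1\}\cap\overline U,\qquad h_0>0 .
\]
This set is compact in the $w$-plane, because $h\to0$ when $x\to+\infty$ with $y$ bounded. On it, $\dot y=\partial_xh$ is bounded away from zero. Hence the duration and the twist are bounded.

The last statement follows from (A3).
\end{proof}

By Lemmas~\ref{lem:monotone} and~\ref{lem:twist}, every closed orbit of $A$ which meets $\page$ at most once must leave $\overline U$. So, by the usual transversality argument, a generic perturbation of $A$ outside $\overline U$ makes an adapted form nondegenerate.

\begin{Lem}\label{lem:complete}
The path $\psi_t$ defined by \eqref{eq:psi} with these $A$, $s$ and $h$ is a complete wrapping.
\end{Lem}

\begin{proof}
We check the conditions of Lemma~\ref{lem:wrapping}. For $0<t\le s$ the map $A^t$ rotates $N$ through the angle $t$, which gives (1).

For (2), put $e=h+\kappa r$. Here $0\le\kappa\le1$ is a cut-off function on $Y$, supported in $U$ and equal to $1$ near $N$. The zero set of $e$ is $N\cap\{r=0\}=\ff$. Along the trajectory of $h$ through $z$, the function $h$ is constant and at most $A(z)$. The function $r$ is constant on each interval of time spent in $U$. Either this interval contains the time $0$, and then $r\le2A(z)/m(0)$ up to the small error $\sigma$. Or it has an end on $\partial U$, where $r\le|w|^2\le3A=3h$. In both cases $e(h^tz)\le C_0A(z)$ for a uniform constant $C_0$.
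\end{proof}

\subsection{The crossings}

\begin{Prop}\label{prop:crossings}
Let $\alpha$ be a nondegenerate adapted form. There is a constant $T_1>0$ such that the crossings of $\psi_t$ are exactly the following.
\begin{enumerate}
\item[$(1)$] For each closed orbit $\gamma$ of period $T$ which is disjoint from $\page$, the rays over $\gamma$, at time $T$. Near these crossings $\psi_t=A^t$.
\item[$(2)$] For each closed orbit $\gamma$ of period $T$ which meets $\page$ exactly once, a single crossing, at time $T+T_1$. It is transverse, has degree $n-\CZ(\gamma)$, and belongs to the free homotopy class of $\gamma$.
\end{enumerate}
\end{Prop}

\begin{proof}
A closed orbit of $A$ of period at most $s$ cannot meet $E$. Indeed, by \ref{R2} it would lie in $E$. Since $w$ rotates there with speed at most $1$, it would lie in the binding. There its twist would be at most $s\,m(0)/2<1$, contradicting (A3). This settles the times $t\le s$.

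For $t>s$ the map $\psi_t$ is conjugate to $\Phi=h^{t-s}\rho$, so we look for the fixed points of $\Phi$. Such a point $z$ gives a loop, made of the \emph{jump} from $z$ to $\rho z$ along the flow of $A$, followed by a trajectory of $h$ from $\rho z$ back to $z$. Both $A$ and $h$ take the same value at $z$ and at $\rho z$, and hence so does $h/A$. Since $h/A<1$ exactly on $E$, the points $z$ and $\rho z$ are either both in $E$ or both outside $E$.

\smallskip

\textbf{Case 1:} $z\notin E$. By \ref{R2}, the jump does not meet $E$, so it is also a trajectory of $h$. The loop is thus a closed orbit of $h$, of period $t$. By Lemma~\ref{lem:monotone}, it neither enters $E$ nor lies in $E$. So it is a closed orbit of $A$ disjoint from $\page$. Conversely, by \ref{R3}, we have $h=A$ near any such orbit. This gives the crossings in (1).

\smallskip

\textbf{Case 2:} $z\in E$. Along the flow of $A$ in $U$ we have $|\dot c|<2$, and $c\le-\frac12$ on $\partial U$. Since $s\le\frac1{10}$, the jump stays in $U$. So $r$ and $u$ have the same values at $z$ and at $\rho z$. The same is true for $c$, because $g$ is injective on $(-\frac14,1]$. It follows that $w(\rho z)$ is equal to $w(z)$ or to its complex conjugate.

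We have $z\notin N$, since otherwise $\rho z=z$, which we excluded at the start. We claim that $y(\rho z)>y(z)$. If the trajectory of $h$ stays in $E$, this follows from Lemma~\ref{lem:monotone}. If it leaves $E$ and comes back, then $y(\rho z)>0>y(z)$ by the same lemma and \ref{R1}. Therefore $y(\rho z)=-y(z)>0$. Along the flow of $A$ in $U$, the derivative $\dot y$ has the sign of $x$. So the jump crosses the positive real axis, and by symmetry its midpoint lies in the interior of $\page$.

By Lemma~\ref{lem:twist}(b), the trajectory of $h$ cannot stay in $\overline U$. It therefore leaves $E$ at a point $z_1$, later leaves $U$, and finally enters $E$ at a point $z_2$, after which it remains in $E$. Between $z_1$ and $\partial U$ the functions $r$ and $A$ are constant, and $r\le u^2$ on $\partial U$. Since $\sigma$ is small, $u^2>r/2$ at $z_1$.

On the part of the loop from $z_2$ to $z_1$, which contains the jump, $r$ is constant and $u^2\ge2h(z_1)=u(z_1)^2>r/2$. This forces $r<2|w|^2$. Hence, near this part of the loop,
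\begin{equation}\label{eq:split}
A=\zeta,\qquad h=\zeta\,G(\theta),\qquad\text{where }G(\theta)=g(\cos\theta).
\end{equation}
Neither flow moves $p$. Define $\theta_E\in(\frac\pi2,\pi)$ by $\cos\theta_E=-\frac14$. Then $z_2=(p,\zeta,-\theta_E)$ and $z_1=(p,\zeta,\theta_E)$, with the same $p$ and the same $\zeta$. So the flow of $A$ also takes $z_2$ to $z_1$. Replacing this part of the loop by the trajectory of $A$ gives a closed orbit $\gamma$ of $A$. It meets $\page$ exactly once and is homotopic to the loop.

Conversely, let $\gamma$ be a closed orbit of period $T$ which meets $\page$ exactly once. It leaves $\overline U$ by Lemma~\ref{lem:twist}(a). It passes through $E$ once, from a point $z_2$ to a point $z_1$, and the argument above shows that \eqref{eq:split} holds along this passage. The trajectory of $h$ starting at $z_2$ satisfies $\dot\theta=G(\theta)$, so it reaches $\theta=-s/2$ at exactly one point $z$. Since $G$ is even, $\rho z$ lies on the trajectory of $h$ which ends at $z_1$. Thus $z$ is a fixed point of $\Phi$ for $t=T+T_1$, where
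\[
T_1=s-2\theta_E+2\int_{s/2}^{\theta_E}\frac{d\theta}{G(\theta)}>0 .
\]
These two constructions are mutually inverse.

\smallskip

\textbf{Transversality.} Let $v\in\ker(d_z\Phi-1)$. Since $h\circ\Phi=h\circ\rho$, we have $d(h\circ\rho-h)(v)=0$. Near $z$,
\[
h\circ\rho-h=\zeta\,\big(G(\theta+s)-G(\theta)\big).
\]
At $\theta=-s/2$ the differential of this function is $2\zeta\,G'(s/2)\,d\theta$, and $G'(s/2)>0$. So $v$ is tangent to the hypersurface $\Sigma=\{\theta=-s/2\}$. After subtracting a multiple of $Z$, we may assume that $v$ is also tangent to a level set of $h$.

Let $R\colon\Sigma\to\Sigma$ be the map, defined near $z$, which applies $\rho$ and then follows the flow of $h$ back to $\Sigma$. The vectors $d\Phi(v)$ and $dR(v)$ differ by a multiple of $X_h$, which is transverse to $\Sigma$. Hence $dR(v)=v$. By \eqref{eq:split}, the restriction of $R$ to a level set of $h$ is conjugate to the Poincar\'e return map of $\gamma$. Since $\gamma$ is nondegenerate, $v=0$.

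\smallskip

\textbf{Degree.} Near $\gamma$, replace $G$ by $G_\eta=1-\eta+\eta G$, for $\eta\in[0,1]$. For every $\eta>0$, the arguments above give a transverse crossing at $\theta=-s/2$. Its degree is therefore independent of $\eta$. For $\eta=0$ we obtain the flow of $A$.

Start on the cone over $\gamma$ at an angle $\theta$ near $-s/2$, jump, and flow until the angle is $\theta$ again. The time required is
\[
\mathrm{const}+\int_{\theta+s}^{\theta_E}\frac{d\theta'}{G_\eta(\theta')}+\int_{-\theta_E}^{\theta}\frac{d\theta'}{G_\eta(\theta')} .
\]
At $\theta=-s/2$ its first derivative vanishes, and its second derivative is
\[
\frac{2\eta\,G'(s/2)}{G_\eta(s/2)^2},
\]
which is positive already to first order in $\eta$. So for small $\eta$ our crossing is a nondegenerate local minimum of the crossing time in a perturbation of $A^t$. By Lemma~\ref{lem:circle} and the comment after it, its degree is $n-\CZ(\gamma)$.
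\end{proof}

\subsection{Geometric interpretation of the Hochschild cohomology}

\begin{Thm}\label{thm:orbits}
Let $(X,\ff)$ be a Weinstein pair of dimension $2n$, and let $\alpha$ be a nondegenerate adapted contact form. Then $\HH^*(\W(X,\ff))$ is the cohomology of a complex $C^*$ with a basis consisting of
\begin{enumerate}
\item[$(1)$] a homogeneous basis of $\rmH^*(X;\bbK)$,
\item[$(2)$] two elements, of degrees $n-\CZ(\gamma)-1$ and $n-\CZ(\gamma)$, for each closed Reeb orbit $\gamma$ disjoint from $\page$,
\item[$(3)$] one element, of degree $n-\CZ(\gamma)$, for each closed Reeb orbit $\gamma$ meeting $\page$ exactly once.
\end{enumerate}
The differential vanishes on $\rmH^*(X;\bbK)$. It preserves free homotopy classes, where $\rmH^*(X;\bbK)$ belongs to the trivial class. It does not increase length, where the length of a generator is $0$ in case $(1)$, the period in case $(2)$, and the period plus $T_1$ in case $(3)$.
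\end{Thm}

\begin{proof}
By Theorem~\ref{thm:SH} and Lemma~\ref{lem:complete}, $\HH^*(\W(X,\ff))\cong\varinjlim_t\HF^*(\psi_t)$. For small $t_0>0$ there is no crossing in $(0,t_0]$, and $\HF^*(\psi_{t_0})\cong\rmH^*(X;\bbK)$ by \ref{W1}.

The crossings in a bounded interval of time form a compact set. By Proposition~\ref{prop:crossings} and nondegeneracy, this set consists of isolated points and isolated circles, so there are finitely many of them. For each circle we apply Lemma~\ref{lem:circle}, with a function $\chi$ supported near the circle such that $\chi/A$ has two critical points on it. We switch this perturbation on only during a short interval of time. A further small perturbation separates simultaneous crossings. All these changes are homotopies of positive isotopies with fixed ends, so they do not affect the direct limit.

We obtain a sequence of graded vector spaces
\[
\rmH^*(X;\bbK)=V_0\longrightarrow V_1\longrightarrow V_2\longrightarrow\cdots
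\]
with limit $\HH^*(\W(X,\ff))$, in which each map comes from a single transverse crossing. These crossings correspond to the elements in (2) and (3), with the stated degrees and in order of length.

We construct complexes $C_0\subset C_1\subset\cdots$ with compatible isomorphisms $\rmH^*(C_i)\cong V_i$, starting from $C_0=V_0$. Suppose that $V_i\to V_{i+1}$ comes from a crossing of degree $d$, and apply Lemma~\ref{lem:wall}. If the map is injective, we adjoin to $C_i$ a cocycle of degree $d$. If it is surjective, we adjoin a generator of degree $d$ whose differential is a cocycle of $C_i$ representing a generator of the kernel. In both cases the new element is placed in the class of the crossing. The union $C^*$ of the $C_i$ has the required properties.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Surfaces and graded gentle algebras}

Let $X$ be the completion of a compact connected oriented surface $S$ with boundary, graded by a line field, and let $\ff\subset\partial S$ be finite. If $\ff\neq\emptyset$, then $\W(X,\ff)$ is Morita equivalent to a homologically smooth graded gentle algebra \cite{HKK,LP}. The page is $\ff$ itself, and the nondegeneracy condition is empty. The closed Reeb orbits are the multiples $b^k$, $k\ge1$, of the boundary components $b$. We have $\CZ(b^k)=-k\,\mathrm w(b)$, where the winding number $\mathrm w(b)$ is normalised to be $-2$ for the disc. If $b$ carries $l$ stops, then $b^k$ meets the page $kl$ times.

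Table~\ref{table:surfaces} lists the resulting generators of $C^*$, next to the basis elements of \cite[Theorem 3.4]{BSSWW}. Their degrees agree with those in \cite{BSSWW}.

\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Geometry & Degrees of the generators of $C^*$ & Types in \cite{BSSWW}\\ \hline
$\rmH^0(S)$ and $\rmH^1(S)$ & $0$ and $1$ & $(\mathrm{G_I})$, $(\mathrm{G_{IV}})$\\ \hline
$b$ has no stop & $k\,\mathrm w(b)$ and $k\,\mathrm w(b)+1$, for $k\ge1$ & $(\mathrm{G_{III}})$, $(\mathrm{G_V})$\\ \hline
$b$ has one stop & $\mathrm w(b)+1$ & $(\mathrm{G_{II}})$, $(\mathrm{G_{VI}})$\\ \hline
$b$ has at least two stops & no generators & none\\ \hline
\end{tabular}}
\medskip
\caption{The generators of Theorem~\ref{thm:orbits} for a surface.}
\label{table:surfaces}
\end{table}

If $S$ is not a disc, the loops $b^k$ are non contractible and pairwise not freely homotopic. So the differential can only connect the two generators of one multiple of a component without stops. The parity condition in \cite{BSSWW} says that these two cancel exactly when $k\,\mathrm w(b)$ is odd and $\operatorname{char}\bbK\neq2$. If every boundary component has a stop, the differential vanishes, and without any algebraic calculation we get
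\[
\HH^*(\W(X,\ff))\cong\rmH^*(S;\bbK)\oplus\bigoplus_{b\text{ with one stop}}\bbK[-\mathrm w(b)-1].
\]

\begin{Ex}
The Kronecker algebra corresponds to an annulus with one stop on each boundary component and winding numbers zero. Its three-dimensional first Hochschild cohomology comes from $\rmH^1(S)$ and the two boundary circles. For the disc with one stop, the boundary circle gives a generator of degree $-1$, which cancels the unit.
\end{Ex}

\subsection{Deformations and closed orbits}

For a nondegenerate adapted form, let $N_0(j)$ (resp.\ $N_1(j)$) be the number of closed orbits of index $j$ which are disjoint from the page (resp.\ meet it exactly once).

\begin{Cor}\label{cor:bound}
For every integer $d$,
\[
\dim\HH^d(\W(X,\ff))\le\dim\rmH^d(X;\bbK)+N_0(n-d)+N_0(n-d-1)+N_1(n-d).
\]
In particular, if $\rmH^2(X;\bbK)=0$ and $N_0(n-2)=N_0(n-3)=N_1(n-2)=0$, then $\HH^2(\W(X,\ff))=0$.
\end{Cor}

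\begin{proof}
The right hand side of the inequality is $\dim C^d$.
\end{proof}

For surfaces, the orbits contributing to $C^2$ include the boundary components with one stop and winding number $1$, and those with no stop and winding number $1$ or $2$. These are among the components which are partially compactified in the deformations of \cite{BSW}.

\begin{Cor}\label{cor:existence}
Suppose that the graded vector spaces $\HH^*(\W(X,\ff))$ and $\rmH^*(X;\bbK)$ are not isomorphic. Then every adapted contact form, degenerate or not, has a closed Reeb orbit which meets the page at most once.
\end{Cor}

\begin{proof}
A form without such an orbit is nondegenerate, and for it $C^*=\rmH^*(X;\bbK)$.
\end{proof}

\begin{Rmk}
Let $Q$ be a closed real analytic manifold and $\ff\subset\partial_\infty T^*Q$ a closed real analytic Legendrian. By \cite{GPS3}, $\W(T^*Q,\ff)^{\mathrm{op}}$ is Morita equivalent to the category of compact objects among the sheaves on $Q$ with microsupport at infinity in $\ff$. Our results therefore also describe the Hochschild cohomology of this category of sheaves.
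\end{Rmk}

\subsection{Open books}

Suppose that every Reeb trajectory of a nondegenerate adapted form meets the page, as happens for a suitable form when $\page$ is the page of an open book supporting the contact structure. Then there are no generators of type (2). Those of type (3) are the fixed points of the first return map $\mu$ of the interior of $\page$, that is, of the monodromy. Theorem~\ref{thm:orbits} gives a long exact sequence
\[
\cdots\to\rmH^d(X;\bbK)\to\HH^d(\W(X,\ff))\to\rmH^d(C_\mu)\to\rmH^{d+1}(X;\bbK)\to\cdots,
\]
where $C_\mu=C^*/\rmH^*(X;\bbK)$ has the fixed points of $\mu$ as a basis. This is the shape of the sequence conjectured in \cite{Sei01} for Lefschetz fibrations. We have not compared the differential of $C_\mu$ with the Floer differential of $\mu$.

\begin{Ex}
Let $\bbK=\bbC$, and let $X=(\bbC^*)^2$ with the stop given by a distant fibre of $z_1+z_2+(z_1z_2)^{-1}$. Then $\W(X,\ff)$ is generated by Lefschetz thimbles \cite{GPS2} and is Morita equivalent to the derived category of $\mathbb P^2$ \cite{AKO}. Its Hochschild cohomology has dimensions $1,8,10$ in degrees $0,1,2$, whereas the Betti numbers of $X$ are $1,2,1$. By Corollary~\ref{cor:bound}, any return map $\mu$ as above has at least $6$ fixed points of index $1$ and at least $9$ of index $0$. Comparing Euler characteristics alone would give only $3$ fixed points.
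\end{Ex}

\begin{thebibliography}{88}

\bibitem{AKO}
D.~Auroux, L.~Katzarkov and D.~Orlov, \emph{Mirror symmetry for weighted projective planes and their noncommutative deformations}, Ann. of Math., \textbf{167} (2008), 867--943.

\bibitem{Bai}
S.~Bai, \emph{Twisted Shklyarov pairings and applications}, slides of a talk on joint work in progress with P.~Seidel, Miami, January 2023.

\bibitem{BC}
S.~Bai, L.~C\^ot\'e, \emph{On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov}, arXiv: 2110.10663, (2021).

\bibitem{BSW}
S.~Barmeier, S.~Schroll and Z.~Wang, \emph{Deformations of partially wrapped Fukaya categories of surfaces}, arXiv: 2512.16354, (2025).

\bibitem{BSSWW}
X.~Bian, S.~Schroll, A.~Solotar, X.~Wang and C.~Wen, \emph{Hochschild cohomology of graded skew-gentle algebras: Gerstenhaber algebra structure and geometric interpretation}, arXiv: 2601.05325, (2026).

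\bibitem{BO}
F.~Bourgeois, A.~Oancea, \emph{Symplectic homology, autonomous Hamiltonians, and Morse--Bott moduli spaces}, Duke Math. J., \textbf{146} (2009), 71--174.

\bibitem{CDGG}
B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv: 1712.09126, (2017).

\bibitem{CSSS}
C.~Chaparro, S.~Schroll, A.~Solotar and M.~Su\'arez-\'Alvarez, \emph{The Hochschild cohomology and the Tamarkin--Tsygan calculus of gentle algebras}, arXiv: 2311.08003, (2023).

\bibitem{CFHW}
K.~Cieliebak, A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology II: stability of the action spectrum}, Math. Z., \textbf{223} (1996), 27--45.

\bibitem{CGHH}
V.~Colin, P.~Ghiggini, K.~Honda and M.~Hutchings, \emph{Sutures and contact homology I}, Geom. Topol., \textbf{15} (2011), 1749--1842.

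\bibitem{Gan}
S.~Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, arXiv: 1304.7312, (2013).

\bibitem{GPS1}
S.~Ganatra, J.~Pardon and V.~Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. Inst. Hautes \'Etudes Sci., \textbf{131} (2020), 73--200.

\bibitem{GPS2}
S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc., \textbf{37} (2024), 499--635.

\bibitem{GPS3}
S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math., \textbf{199} (2024), 943--1042.

\bibitem{HKK}
F.~Haiden, L.~Katzarkov and M.~Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. Inst. Hautes \'Etudes Sci., \textbf{126} (2017), 247--318.

\bibitem{KSZ}
C.~Kuo, V.~Shende and B.~Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv: 2312.11447, (2023).

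\bibitem{LP}
Y.~Lekili, A.~Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann., \textbf{376} (2020), 187--225.

\bibitem{LW}
X.~Lu, Z.~Wang, \emph{Hochschild cohomology of the symmetric square of an annulus with stops}, arXiv: 2607.25944, (2026).

\bibitem{MU}
W.~Merry, I.~Uljarevi\'c, \emph{Maximum principles in symplectic homology}, Israel J. Math., \textbf{229} (2019), 39--65.

\bibitem{Opp}
S.~Opper, \emph{Hochschild cohomology of graded gentle algebras and intrinsic formality}, arXiv: 2601.06018, (2026).

\bibitem{Sei01}
P.~Seidel, \emph{More about vanishing cycles and mutation}, in: Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, (2001), 429--465.

\bibitem{Sei17}
P.~Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. II}, arXiv: 1404.1352, (2014).

\bibitem{Syl}
Z.~Sylvan, \emph{On partially wrapped Fukaya categories}, J. Topol., \textbf{12} (2019), 372--441.

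\bibitem{Ulj}
I.~Uljarevi\'c, \emph{Selective symplectic homology with applications to contact non-squeezing}, Compos. Math., \textbf{159} (2023), 2458--2482.

\end{thebibliography}

\end{document}
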